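# The Mumford–Shah conjecture for anisotropic and vectorial free discontinuity functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in the plane, the jump set of an almost minimiser of a free discontinuity functional with quadratic bulk energy is a locally finite union of rectifiable arcs. The surface density is an arbitrary norm, possibly crystalline, the unknown is vector valued, and the coefficients are only continuous. The number of arcs satisfies a scale-invariant bound. If the norm is uniformly convex and the data are Hölder continuous, the arcs are $C^1$ up to their endpoints; if the norm is also differentiable, all junctions are triple. These functionals arise as $\Gamma$-limits of convolution-type and lattice energies.

## 1. Introduction

Variational approximations make free discontinuity problems computable, and one of their purposes is to reveal what minimisers look like. In the plane, the expected answer was formulated by Mumford and Shah [25] for the functional
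$$\int_\Omega|\nabla u|^2\,dx+\mathcal H^1(J_u)+\int_\Omega|u-g|^2\,dx.\tag{1.1}$$
They conjectured that the closure of $J_u$ is a locally finite union of $C^1$ arcs, which end at crack tips or meet in threes.

The approximating energies, however, lead to (1.1) only under symmetry assumptions. Gobbino [21] obtained it from finite differences weighted by a radial kernel. Brusca, Donati, Scalabrino, Trifone, and Voglino [7] showed that general energies of this kind have limits with anisotropic and non-homogeneous densities, defined on vector-valued maps. For the model energies
$$\frac1{\varepsilon^2}\int_\Omega\int_\Omega\rho\Big(x,\frac{y-x}\varepsilon\Big)\min\Big\{\frac{|u(y)-u(x)|^2}{\varepsilon^2},\frac1\varepsilon\Big\}\,dx\,dy,\qquad u\colon\Omega\to\mathbb R^m,$$
the slicing computation of [21] leads to
$$F(u,U):=\int_U\sum_{i=1}^mA(x)\nabla u^i\cdot\nabla u^i\,dx+\int_{J_u\cap U}\varphi(x,\nu_u)\,d\mathcal H^1,\tag{1.2}$$
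with $A=\int\rho\,\xi\otimes\xi\,d\xi$ and $\varphi(\nu)=\int\rho\,|\xi\cdot\nu|\,d\xi$. The standard scheme on the square lattice gives $\varphi(\nu)=|\nu_1|+|\nu_2|$, as shown by Chambolle [8]. In homogenisation, $\varphi$ is known only through a cell formula [6] and need not be differentiable [9]. A structure theory for these limits should therefore allow every norm.

For (1.1), the theory began with the density estimates of De Giorgi, Carriero, and Leaci [17] and the partial regularity theorems of David [13] and Ambrosio, Fusco, and Pallara [2]. Bonnet [4] classified the global minimisers with connected jump set, and Bonnet and David [5] and David and Léger [15] treated further classes. Spirals at crack tips were excluded by Andersson and Mikayelyan [3] and by De Lellis, Focardi, and Ghinassi [19]. We refer to [14, 18] for full accounts.

The conjecture for (1.1) was proved in September 2026 by Deangelis [16], and also in the preprint [26]. The proof in [16] excludes compact pieces of the jump set of a global minimiser by translating them, and concludes through the results just listed. For connected cracks in linearised elasticity see [23].

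Our purpose is to prove the conjecture for the whole class (1.2). To our knowledge, it was open for non-Euclidean norms, for $m>1$, and for almost minimisers. The isotropic strategy, a classification of global minimisers followed by $\varepsilon$-regularity, does not carry over. For general norms, flat jump sets need not be $C^1$, and global minimisers may have quadruple junctions or several unbounded components (Remark 3.4). Moreover, the energy density of a crack tip depends on its direction. The densities at zero and at infinity, whose equality drives the classification in [4], therefore have no reason to agree.

Our first main result, Theorem 3.1, bounds the number of arcs for every norm. The second, Theorem 3.2, describes the arcs, the tips, and the junctions. Neither proof uses the regularity theory of (1.1), so they also give a self-contained proof of the original conjecture.

Section 4 contains the density estimates and a compactness theorem, both obtained by standard methods. In Section 5 we show that Bonnet's monotonicity formula holds for every global minimiser. The idea of translating a compact piece of the jump set is that of [16]. We use it in the form of Earnshaw's principle from electrostatics, and combine it with a dilation so that no regular point is needed.

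In Section 6 we observe that the possible densities of crack tips form a null set. Monotonicity then passes to almost minimisers with an error that does not accumulate over scales, and we count the tips in the spirit of [10]. Away from the tips, a second monotone quantity and a John condition like the one in [5] replace $\varepsilon$-regularity.

In Section 7 we prove the $C^1$ regularity. At a tip we compare the remainder in Bonnet's formula with the balance of forces on circles, a tool already present in [15, 20]. This gives a Łojasiewicz-type inequality, which we exploit as in [27]. At junctions we follow Lawlor and Morgan [24].

All our results are interior and planar. Non-quadratic bulk densities, and surface densities depending on $[u]$, are covered only as small perturbations (Remark 3.3).

## 2. Notation and preliminary results

**Notation.** We write $B_r(x)$ for open discs, omitting $x$ if $x=0$, and $a^\perp$ for the rotation of $a$ by $\pi/2$. We set $n:=x/|x|$ and denote radial and tangential derivatives by $\partial_n$ and $\partial_\tau$. An *arc* is a homeomorphic image of $[0,1]$. The positive constants $c,C$ may change from line to line. For a given $u$ we set
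$$\omega(x,r):=\frac1r\int_{B_r(x)}|\nabla u|^2\,dy,\qquad u_{x,r}(y):=r^{-1/2}u(x+ry).$$

**Functions of generalised bounded variation.** We use the notation of [1], and recall that $GSBV^2$ is a vector space [11, Proposition 2.3]. We need the following facts, applied to truncations when necessary.

- **(G1)** Let $K$ be relatively closed in $U$ and of finite length. If $w\in H^1_{\rm loc}(U\setminus K)$ and $\nabla w\in L^2$, then $w\in GSBV^2(U)$ and $\mathcal H^1(J_w\setminus K)=0$ [1, Proposition 4.4].
- **(G2)** Let $w_j\to w$ a.e., with $\|w_j\|_\infty$, $\|\nabla w_j\|_2$, and $\mathcal H^1(J_{w_j})$ bounded. Then $\int_{J_w}\varphi(\nu)\,d\mathcal H^1\le\liminf_j\int_{J_{w_j}}\varphi(\nu)\,d\mathcal H^1$ for every norm $\varphi$ [1, Theorem 5.22].
- **(G3)** In a disc, let $\|\nabla w_j\|_2\le1$ and $\mathcal H^1(J_{w_j})\to0$. After subtracting medians, a subsequence converges a.e. to some $w\in H^1$, and the Dirichlet integral is lower semicontinuous along it [1, Proposition 7.5].

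**Plane topology.** A continuum of finite length is a Lipschitz image of an interval [14, Proposition 30.1]. It is therefore locally connected and arcwise connected. Together with [22, §§47, 57, 61], this gives the following facts for a closed set $K$ of locally finite length.

- **(T1)** A bounded component of $K$ lies in a compact, relatively open subset of $K$. A point $a\in B_R$ of an unbounded component is joined to $\partial B_R$ by an arc in $K$.
- **(T2)** If $K$ is compact and separates two points, it contains a Jordan curve separating them.

The winding number of a closed Lipschitz curve $\gamma$ is an integer-valued $SBV$ function that vanishes outside the convex hull of $\gamma$. Its derivative is, up to sign, the image under $\gamma$ of the measure $\dot\gamma^\perp dt$.

**Stream functions.** Let $K$ be relatively closed in a disc $B$ centred at $0$, and of finite length. Let $\mathcal T(B)$ be the space of functions in $H^1(B\setminus K;\mathbb R^m)$ vanishing near $\partial B$. Suppose that $G\in L^2(B;\mathbb R^{m\times2})$ is a gradient in $B\setminus K$ and that
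$$\int_BG:\nabla\psi\,dx=0\qquad\text{for all }\psi\in\mathcal T(B).\tag{2.1}$$
Then $G^i=(\nabla v^i)^\perp$ for some $v\in H^1(B;\mathbb R^m)$. This *stream function* is harmonic off $K$ and quasi everywhere constant on each arc of $K$ [12, Theorem 4.2].

Assume that $v=0$ q.e. on $K\cap B_\varrho$. Testing $\Delta v=0$ with radial cut-offs of $v$ gives, for a.e. $r<\varrho$,
$$\int_{B_r}|G|^2=\int_{\partial B_r}v\cdot\partial_nv,\tag{2.2}$$
and hence Bonnet's formula
$$r\frac d{dr}\Big(\frac1r\int_{B_r}|G|^2\Big)=\int_{\partial B_r}\Big|\partial_nv-\frac v{2r}\Big|^2+\int_{\partial B_r}\Big(|\partial_\tau v|^2-\frac{|v|^2}{4r^2}\Big).\tag{2.3}$$
By Wirtinger's inequality, the last integral is non-negative for a.e. $r$ such that $\partial B_r$ meets $K$.

**Crack tips.** For $\xi\in\mathbb R^m$ and $e\in\mathbb S^1$ we set
$$v_{\xi,e}:=\xi\,|x|^{1/2}\sin(\theta/2),$$
where $\theta\in[0,2\pi]$ is the angle from $e$ to $x$. Let $G_{\xi,e}$ be the corresponding field. Its rows are parallel to $n+e$, and $|G_{\xi,e}|^2=|\xi|^2/(4|x|)$.

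Define $\mathsf B(G):=2G^TGn-|G|^2n$. Each row $G^i$ contributes $|G^i|^2$ times the reflection of $n$ in the line it spans. Therefore
$$|\mathsf B(G)|\le|G|^2,\qquad\mathsf B(G_{\xi,e})=|G_{\xi,e}|^2e.\tag{2.4}$$
If $\zeta$ is Lipschitz, non-increasing, and compactly supported, and $w_t:=w\circ({\rm id}+t\zeta(|\cdot|)z)^{-1}$ with $z\in\mathbb R^2$, a change of variables gives
$$\int\big(|\nabla w_t|^2-|\nabla w|^2\big)\,dx=t\int|\zeta'(|x|)|\,\mathsf B(\nabla w)\cdot z\,dx+O(t^2).\tag{2.5}$$

## 3. Setting of the problem and main results

**Constant coefficients.** Fix $m\ge1$ and a norm $\varphi$ on $\mathbb R^2$. We set
$$\|\tau\|:=\varphi(\tau^\perp),\qquad\ell(S):=\int_S\varphi(\nu)\,d\mathcal H^1,\qquad F_0(u,U):=\int_U|\nabla u|^2\,dx+\ell(J_u\cap U).$$
Thus $\ell$ is length in the norm $\|\cdot\|$. For $\delta\in[0,1]$, a function $u\in GSBV^2_{\rm loc}(\Omega;\mathbb R^m)$ is a *$\delta$-minimiser* if
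$$F_0(u,B_r(x))\le F_0(w,B_r(x))+\delta r\qquad\text{whenever }\{w\ne u\}\subset\subset B_r(x)\subset\subset\Omega.\tag{3.1}$$
We denote by $K$ the support of $\mathcal H^1\llcorner J_u$ in $\Omega$. For small $\delta$, Lemma 4.1 shows that $K$ is the closure of $J_u$ and differs from it by a null set.

We call $e\in\mathbb S^1$ *principal* if $\|y\|\ge\|e\|\,e\cdot y$ for all $y$. For a differentiable norm, these are its critical points on $\mathbb S^1$.

**Theorem 3.1.** *There exist $\delta>0$ and $N\in\mathbb N$, depending only on $\varphi$ and $m$, with the following property. Let $u$ be a $\delta$-minimiser in $B_{r/\delta}(x)$. Then, for some $\varrho\in(r,2r)$, the set $K\cap\overline B_\varrho(x)$ contains no Jordan curve. Apart from finitely many points of $\partial B_\varrho(x)$, it is the union of at most $N$ rectifiable arcs that meet only at their endpoints.*

**Variable coefficients.** Let $A$ be a continuous field of symmetric positive definite matrices on $\Omega$. Let $\varphi$ be continuous on $\Omega\times\mathbb R^2$, with $\varphi(x,\cdot)$ a norm for every $x$. We call $u$ an *almost minimiser* of (1.2) if (3.1) holds with $F$ in place of $F_0$ and $h(r)$ in place of $\delta$, where $h$ is non-decreasing and $h(0^+)=0$.

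For the regularity of the arcs we use the following hypothesis.

**(H)** There are $\alpha\in(0,1]$, $q\ge2$, and $c,C>0$ such that $h(r)\le Cr^\alpha$, the functions $A$ and $\varphi(\cdot,\nu)$ are $\alpha$-Hölder uniformly for $\nu\in\mathbb S^1$, and
$$\varphi(x,\nu')-p\cdot\nu'\ge c|\nu'-\nu|^q\qquad\text{for all }x\in\Omega,\ \nu,\nu'\in\mathbb S^1,\ p\in\partial_\nu\varphi(x,\nu).$$

**Theorem 3.2.** *Let $u$ be an almost minimiser of $F$ and let $x\in K$.*

1. *Near $x$, the set $K$ consists of finitely many arcs, say $k(x)\ge1$, which start at $x$ and are otherwise disjoint. Points $a,b\in K$ close to $x$ are joined in $K$ by an arc of length at most $C|a-b|$. The set $\{k\ne2\}$ is locally finite in $\Omega$.*
2. *Choose linear coordinates in which $A(x)=I$, and let $\|\cdot\|$ correspond to $\varphi(x,\cdot)$. The limit $\vartheta:=\omega(x,0^+)$ exists, and $\vartheta>0$ if and only if $k(x)=1$. In that case every sequence $r_j\to0$ has a subsequence along which $(K-x)/r_j\to[0,\infty)e$ and $\nabla u_{x,r_j}\to G_{\xi,e}$ in $L^2_{\rm loc}$, where $e$ is principal and $\frac\pi2|\xi|^2=\|e\|=\vartheta$.*
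3. *Under (H), the set $K$ is a $C^1$ curve near every point with $k=2$, and all the arcs in (1) are $C^1$ up to and including $x$.*
4. *If, in addition to (H), $\varphi(x,\cdot)$ is differentiable away from $0$, then $k(x)\le3$. At a triple junction the outgoing tangents satisfy $\sum_i\nabla_\nu\varphi(x,\tau_i^\perp)=0$.*

Theorem 3.1 is proved in Section 6. Theorem 3.2 is the union of Propositions 7.2–7.5.

**Remark 3.3.** A minimiser of $F+\int|u-g|^2$ with $g$ bounded is an almost minimiser with $h(r)=Cr$, as one sees by projecting competitors on a ball. If $\varphi(\nu)=\int\rho(\xi)|\xi\cdot\nu|\,d\xi$ with $\rho\ge0$ and $\rho\ge c_0>0$ near $0$, then $\varphi$ is differentiable and is a positive multiple of $|\nu|$ plus a seminorm. All parts of Theorem 3.2 then apply, with $q=2$.

Theorem 3.1 also covers local minimisers of functionals with Borel densities, as in [7], provided that
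$$\big|f_{\rm bulk}(x,L)-|L|^2\big|\le\eta|L|^2+\Lambda,\qquad|f_{\rm surf}(x,\zeta,\nu)-\varphi(\nu)|\le\eta$$
with $\eta$ small. Indeed, these are $C\eta$-minimisers in small discs.

**Remark 3.4.** Some hypothesis on $\varphi$ is needed in (3) and (4). Let $\varphi(\nu)=|\nu_1|+|\nu_2|$. Slicing in the coordinate directions shows that a piecewise constant function with large jumps is a minimiser in a disc if almost every horizontal and vertical line meets its jump set at most once. Hence $K$ can be any monotone curve, a cross, or the boundary of $\{x_1,x_2>1\}\cup\{x_1,x_2<-1\}$.

## 4. Density estimates and compactness

In Sections 4–6, constants depend only on $\varphi$ and $m$.

Rescaling may produce infinite jumps. To record them, in Sections 4 and 5 we let functions and competitors take values in the group $\mathbb G:=\mathbb R^m\times\mathbb Z$. Rescalings leave the values of the last component unchanged. A $\delta$-minimiser with values in $\mathbb R^m\times\{0\}$ remains one in this wider class, because deleting the last component of a competitor does not increase its energy. A *global minimiser* is a $\mathbb G$-valued $0$-minimiser in $\mathbb R^2$.

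Comparison with functions that are constant in a disc gives
$$E(x,r):=F_0(u,B_r(x))/r\le C.\tag{4.1}$$

We shall glue two functions $u,w$ as follows. Fix $\Pi\in C^1_c(\mathbb R^{m+1};\mathbb R^m\times\{0\})$ with $\Pi(y)=y$ for $y\in\mathbb G$, $|y|<1$. Let $a<t<b$ and $R:=B_b\setminus B_a$. Let $\zeta\in C_c^\infty(B_b;[0,1])$ equal $1$ near $\overline B_a$. With $d:=w-u$, the function
$$z:=u+\zeta\,\Pi(d)+\chi_{B_t}\big(d-\Pi(d)\big)$$
equals $w$ in $B_a$ and $u$ near $\partial B_b$. For a.e. $t$ it satisfies
$$\begin{aligned}\int_{B_b}|\nabla z|^2&\le\int_{B_a}|\nabla w|^2+C\int_R\big(|\nabla u|^2+|\nabla w|^2+|\nabla\zeta|^2|\Pi(d)|^2\big),\\ \ell(J_z\cap B_b)&\le\ell(J_w\cap B_b)+\ell(J_u\cap R)+\ell(\partial B_t\cap\{|d|\ge1\}).\end{aligned}\tag{4.2}$$

The next lemma adapts the argument of [17].

**Lemma 4.1.** *There is $\eta\in(0,1)$ such that every $\delta$-minimiser satisfies, for $B_r(x)\subset\Omega$,*
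$$\mathcal H^1(J_u\cap B_r(x))\le\eta r\quad\Longrightarrow\quad E(x,r/4)\le\max\{E(x,r)/2,\ \delta/\eta\}.\tag{4.3}$$
*If $\delta$ is small, then $\mathcal H^1(J_u\cap B_r(x))\ge cr$ for $x\in K$. Moreover, $\mathcal H^1(K\setminus J_u)=0$ and $u$ is locally $\frac12$-Hölder off $K$.*

*Proof.* Suppose that (4.3) fails in $B_1$ for $\delta_j$-minimisers $u_j$, with $\eta=1/j$. Then $E_j:=F_0(u_j,B_1)>0$ and $\delta_j/E_j\to0$. Multiply the first $m$ components of $u_j$ by $E_j^{-1/2}$. The resulting functions $\hat u_j$ minimise $\int|\nabla\cdot|^2+\ell/E_j$ up to $o(1)$. Their energy measures have mass one and, along a subsequence, converge to a measure $\mu$ with $\mu(\overline B_{1/4})\ge1/8$. By (G3) we may assume that $\hat u_j\to\hat u\in H^1$ a.e., with $|\nabla\hat u|^2dx\le\mu$.

Let $\mu(\partial B_a)=0$ and let $w\in H^1$ equal $\hat u$ outside $B_a$. By slicing, there are $t_j\in(a,b)$ such that, on $\partial B_{t_j}$, the function $w-\hat u_j$ has no jumps, has bounded Dirichlet integral, and tends to $0$ in measure. It then tends to $0$ uniformly there, so the last term of (4.2) vanishes. Letting $j\to\infty$ and then $b\to a$ gives $\mu(B_a)\le\int_{B_a}|\nabla w|^2$. Hence $\hat u$ is harmonic and $\mu=|\nabla\hat u|^2dx$. This yields $\mu(\overline B_{1/4})\le1/16$, a contradiction.

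Now let $\kappa:=\min_{\mathbb S^1}\varphi$ and $\delta\le\kappa\eta^2$. Suppose that $\mathcal H^1(J_u\cap B_r(x))\le cr$ with $c$ small. By (4.1), a bounded number of applications of (4.3) gives $E(x,4^{-j}r)\le\kappa\eta$, and (4.3) propagates this to all larger $j$. This is impossible if $\mathcal H^1(J_u\cap B_s(x))/s\to2$. Such points are dense in $K$, which proves the lower bound.

The equality $\mathcal H^1(K\setminus J_u)=0$ follows from [1, Theorem 2.56]. The Hölder bound follows from (4.1) and Morrey's lemma. ∎

**Proposition 4.2.** *Let $u_j$ be $\delta_j$-minimisers in $B_{R_j}$, with $\delta_j\to0$ and $R_j\to\infty$. There are a subsequence and a global minimiser $u$ such that:*

- *(a) $K_j\to K$ in the sense of Kuratowski;*
- *(b) $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}$, and $\ell\llcorner K_j\overset*\rightharpoonup\ell\llcorner K$;*
- *(c) for $x\notin K$, $u_j-u_j(x)\to u-u(x)$ locally uniformly in the component of $\mathbb R^2\setminus K$ containing $x$;*
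- *(d) if $x,y\notin K$ and $u_j(x)-u_j(y)\to0$, then $u(x)=u(y)$.*

*Proof.* Let $K$ be a Kuratowski limit of $K_j$, and let $\mu$ be a limit of the energy measures. By Lemma 4.1, $\mathcal H^1\llcorner K\le C\mu$.

Choose a point $x_i$ in each component of $\mathbb R^2\setminus K$. Along a subsequence, $u_j-u_j(x_i)$ converges locally uniformly in that component. We may also assume that each difference $u_j(x_i)-u_j(x_{i'})$ either converges in $\mathbb R^m\times\{0\}$ or eventually leaves all its bounded subsets. The first alternative is an equivalence relation. Number its classes by $k=1,2,\dots$, and let $c_j^k$ be the value of $u_j$ at one point $x_i$ of class $k$. On the components of class $k$ define
$$u:=\lim_j\,(u_j-c_j^k)+(0,k).$$
Then (c) and (d) hold and $\nabla u_j\rightharpoonup\nabla u$. By (G1), $u\in GSBV^2_{\rm loc}$ and $J_u\subset K$.

For $f\in C_c^1(\mathbb R^m\times(-1,1))$ we have $f(u_j-c_j^k)\to f(u-(0,k))$ a.e. Apply (G2) to vectors formed by finitely many such functions. The jump sets of their limits exhaust $J_u$, so $\ell(J_u\cap U)\le\liminf_j\ell(K_j\cap U)$ for bounded open $U$. In particular, $F_0(u,\cdot)\le\mu$.

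Define $\Psi_j(y,k):=(y,0)+c_j^k$, with $c_j^k:=0$ for unused $k$. Then $\Psi_j(u)-u_j\to0$ a.e., and composition with $\Psi_j$ does not increase $F_0$. Let $\{w\ne u\}\subset\subset B_a$ with $\mu(\partial B_a)=0$. Glue $\Psi_j(w)$ to $u_j$ by (4.2), and let $j\to\infty$ and then $b\to a$. We obtain $\mu(B_a)\le F_0(w,B_a)$.

Hence $u$ is a global minimiser and $\mu=F_0(u,\cdot)$. Both parts of the energy are lower semicontinuous, so both converge, which is (b). The lower density bound passes to the limit, so $K$ is the support of $\mathcal H^1\llcorner J_u$. ∎

## 5. Global minimisers

Throughout this section $u$ is a global minimiser. By outer variations, $\nabla u$ satisfies (2.1) in every disc. Set
$$\Theta:=\{\|e\|:e\text{ is principal}\},\qquad\theta_*:=\min_{\mathbb S^1}\varphi.$$
The restriction of $\|\cdot\|$ to $\mathbb S^1$ is Lipschitz, and its derivative vanishes at every principal direction where it exists. Hence $\Theta\subset[\theta_*,\infty)$ is a Lebesgue null set.

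The main result of the section is the following.

**Proposition 5.1.** *If $0\in K$, then $\omega(0,\cdot)$ is non-decreasing. If it equals a constant $\vartheta>0$, then $K=[0,\infty)e$ and $\nabla u=G_{\xi,e}$, where $e$ is principal and $\frac\pi2|\xi|^2=\|e\|=\vartheta$. In all cases, $\omega(0,0^+)\in\Theta\cup\{0\}$.*

The proof rests on three lemmas.

**Lemma 5.2.** *The set $\mathbb R^2\setminus K$ has no bounded component.*

*Proof.* Let $W$ be one. Replacing $u$ on $W$ by any constant does not increase the energy, so it produces a global minimiser with the same set $K$.

Choose a point $x$ of the reduced boundary of $W$, with outer normal $\nu$, at which $\omega(x,0^+)=0$ and $K$ has the approximate tangent line $L:=\mathbb R\nu^\perp$. Almost every point of that boundary will do. By Lemma 4.1, $(K-x)/r\to L$. Thus $x-r\nu\in W$ and $x+r\nu\notin W\cup K$ for small $r$.

Give $W$ the value $u(x+r\nu)$, rescale by $r$, and let $r\to0$. Proposition 4.2 yields a global minimiser with zero gradient and jump set $L$, which takes the same value on both sides of $L$. This is absurd. ∎

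**Lemma 5.3.** *The set $K$ has no bounded component.*

*Proof.* Otherwise $K$ has a non-empty compact, relatively open subset, by (T1). Take a regular level set of a cut-off function that separates this subset from the rest of $K$. We obtain a smooth Jordan domain $D$ with $\partial D\cap K=\emptyset$ and $S:=K\cap D\ne\emptyset$.

Subtract a constant, and project $u|_D$ on a large ball of $\mathbb R^m\times\{0\}$. This does not increase the energy, so we may assume that $u$ is bounded and $\mathbb R^m$-valued in $D$.

*Step 1: splitting.* Let $\chi\in C_c^\infty(D)$ equal $1$ near $S$. The function $f:=2\nabla u\nabla\chi+u\Delta\chi$ is smooth and compactly supported, and $\int f=\int\nabla u\nabla\chi=0$. Let $P$ be its Newtonian potential, so that $\Delta P=f$. Set
$$u_1:=\chi u-P,\qquad u_2:=u-u_1.$$
The approximate gradients of $u_1$ and $u_2$ are divergence free in $\mathbb R^2$, and $u_2$ is harmonic in $D$.

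Let $\mathcal C$ be the class of bounded $w\in SBV^2_{\rm loc}(\mathbb R^2;\mathbb R^m)$ such that $J_w\subset\subset D$ and $|w|+|x||\nabla w|=O(1/|x|)$ at infinity. It contains $u_1$. For $w\in\mathcal C$, an integration by parts gives
$$\int\nabla u_2:\nabla w\,dx=-\int_{J_w}[w]\cdot\nabla u_2\,\nu_w\,d\mathcal H^1.$$
Here a cut-off $\zeta_R$ at radius $R$ produces an error $O(R^{-1/2})$, by (4.1). Compare $u$ with $u+\zeta_R(w-u_1)$ and let $R\to\infty$. We find that $u_1$ minimises on $\mathcal C$ the functional
$$\mathcal E(w):=\int|\nabla w|^2\,dx+\ell(J_w)-2\int_{J_w}[w]\cdot\nabla u_2\,\nu_w\,d\mathcal H^1.$$

*Step 2: translations.* For small $z$ we have
$$\mathcal E(u_1(\cdot-z))={\rm const}-2\int_S[u](x)\cdot\nabla u_2(x+z)\,\nu(x)\,d\mathcal H^1.$$
This function of $z$ is harmonic and has a minimum at $0$, so it is constant. Thus all small translates of $u_1$ minimise $\mathcal E$.

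Let $\psi:=u^i\phi$ with $\phi\in C_c^\infty(D;\mathbb R^m)$. The Euler–Lagrange equation of $u_1(\cdot-z)$, tested with $\psi(\cdot-z)$, reads
$$\int\nabla u_1:\nabla\psi\,dx=\int_S[u^i](x)\,\phi(x)\cdot\nabla u_2(x+z)\,\nu(x)\,d\mathcal H^1.$$
The left-hand side does not depend on $z$. Since $\phi$ and $i$ are arbitrary and $[u]\ne0$ a.e. on $S$, we obtain
$$\nabla u_2(x+z)\,\nu(x)=\nabla u_2(x)\,\nu(x)\qquad\text{for a.e. }x\in S\text{ and all }|z|<z_0,\tag{5.1}$$
for some $z_0>0$. This holds first for a countable dense set of $z$, and then for all $z$ by continuity.

*Step 3: dilations.* For $t$ near $1$, use (5.1) with $z=(t-1)x$. It gives
$$\mathcal E\big(t\,u_1(\cdot/t)\big)=at^2+\ell(S)\,t$$
for a constant $a$. Minimality at $t=1$ forces both $a\ge0$ and $2a+\ell(S)=0$. This contradicts $\ell(S)>0$. ∎

The stream function $v$ of $\nabla u$ is defined on $\mathbb R^2$ and is continuous, by (4.1) and Morrey's lemma. It is therefore constant on each arc of $K$.

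**Lemma 5.4.** *The function $v$ is constant on $K$.*

*Proof.* Let $a,b\in K$ and let $R$ be large. By Lemma 5.3 and (T1), there are arcs $\Gamma_a,\Gamma_b\subset K$ from $a,b$ to their first points on $\partial B_R$. If they meet, then $v(a)=v(b)$.

Otherwise, a subsegment of $[a,b]$, final parts of $\Gamma_a$ and $\Gamma_b$, and an arc of $\partial B_R$ bound a Jordan domain $D$. Take $\zeta\in C_c^\infty(B_R)$ equal to $1$ near $[a,b]$, with $\int|\nabla\zeta|^2\le C/\log R$. By Green's formula,
$$\int_D\nabla u\nabla\zeta\,dx=\pm\int_{\partial D}v\,d\zeta=\pm\big(v(a)-v(b)\big).$$
Comparing $u$ with $u+\xi\zeta\chi_D$ for $\xi\in\mathbb R^m$, we get
$$2\,|\xi\cdot(v(a)-v(b))|\le C|\xi|^2/\log R+\|a-b\|.$$
Let $R\to\infty$. Since $\xi$ is arbitrary, $v(a)=v(b)$. ∎

*Proof of Proposition 5.1.* Normalise $v=0$ on $K$. Every circle $\partial B_r$ meets $K$ by Lemma 5.3, so (2.3) gives the monotonicity.

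If $\omega(0,\cdot)\equiv\vartheta>0$, both terms of (2.3) vanish. Hence $v=v_{\xi,e}$ with $\frac\pi2|\xi|^2=\vartheta$. Since $K\subset\{v=0\}$ and $K$ meets every circle, $K=[0,\infty)e$. Apply (2.5) with $\zeta(r)=(1-r)^+$ and use (2.4). Minimality gives
$$t\vartheta\,e\cdot z+\|e-tz\|-\|e\|\ge-Ct^2\qquad\text{for }|z|\le1\text{ and small }t.$$
By convexity, $\vartheta e$ is a subgradient of $\|\cdot\|$ at $e$. This means that $\vartheta=\|e\|$ and $e$ is principal.

The last assertion follows by applying this to a blow-up of $u$ at $0$. ∎

When $\nabla u=0$ we need a second monotone quantity. Set
$$P_r(x):=\{y:\|y-x\|<r\},\qquad\lambda(x,r):=\ell(K\cap P_r(x))/r.$$

**Proposition 5.5.** *Assume that $\nabla u=0$.*

- *(a) Every component of $\mathbb R^2\setminus K$ contains arbitrarily large discs.*
- *(b) If $0\in K$, then $\lambda(0,\cdot)$ is non-decreasing, and its limits at $0$ and $\infty$ are integers. If it is constant, then $0$ lies in the closure of every component of $\mathbb R^2\setminus K$.*

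*Proof.* (a) By (4.1), there are arbitrarily large circles that meet $K$ in at most $C$ points. By Lemma 5.2 there are thus at most $C$ components.

Let $W$ be one of them, and set $V(r):=|W\cap B_r|$. Give $W\cap B_r$ the value of the component with which it shares most of its reduced boundary in $B_r$. Minimality bounds the perimeter of $W$ in $B_r$ by $CV'(r)$. The isoperimetric inequality then gives $V^{1/2}\le CV'$, so $V(r)\ge cr^2$ for large $r$. On the other hand, the density bounds give $|\{{\rm dist}(\cdot,K)\le s\}\cap B_r|\le Csr$ for $s\le r$. This proves (a).

(b) Let $L(r):=\ell(K\cap P_r)$ and $k(r):=\#(K\cap\partial P_r)$. Comparison with the function equal to $u(rx/\|x\|)$ in $P_r$, together with the coarea formula, gives
$$L(r)\le rk(r)\le rL'(r)\qquad\text{for a.e. }r.$$
So $\lambda(0,\cdot)$ is monotone. If it is constant, then $k(r)$ equals this constant $k$ for a.e. $r$. Applying this to blow-ups and blow-downs shows that the two limits are integers.

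Assume now that $\lambda(0,\cdot)\equiv k$, and that a component $W$ satisfies $\overline W\cap\overline P_r=\emptyset$ for some $r$ with $k(r)=k$. The conical competitor in $P_r$ is then a global minimiser. Its jump set $K'$ contains all $k$ radii.

We claim that the $k$ sectors lie in different components of $\mathbb R^2\setminus K'$. Suppose that two of them lie in one component $V$. Then some Jordan curve in $V\cup\{0\}$ leaves $0$ through one sector and returns through the other. It encloses an initial part of one of the radii. The values on the two sides of that radius differ, so one side belongs to a component other than $V$. This component is enclosed by the curve, which contradicts Lemma 5.2.

Together with $W$, we have found $k+1$ unbounded components of $\mathbb R^2\setminus K'$. Hence $k(R)\ge k+1$ for all large $R$, a contradiction. ∎

## 6. Finiteness of the jump set

In this section we prove Theorem 3.1. By scaling, we may take $u$ to be an $\mathbb R^m$-valued $\delta$-minimiser in $B_{1/\delta}$. All arguments by contradiction use Proposition 4.2.

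We say that $u$ is *$\varepsilon$-small* in an open set if it is an $\varepsilon$-minimiser there and $\omega\le\varepsilon$ on every disc contained in that set.

**Lemma 6.1.** *Let $\varepsilon>0$. If $\delta$ is small enough, the following hold for all $x\in K\cap B_3$ and $r\le1$.*

- *(a) $\omega(x,s)\le\omega(x,r)+\varepsilon$ for every $s\le r$.*
- *(b) If $\omega(x,r)\le\theta_*/2$, then $\omega(x,s)\le\varepsilon$ for some $s\le r$.*
- *(c) If $x\in\overline B_2$ and $\omega(x,r)\le\varepsilon$, then $u$ is $C\varepsilon$-small in $B_{r/8}(x)$.*

*Proof.* (a) Fix $t>0$ with $t\notin\Theta$. We claim that, for small $\delta$, the inequality $\omega(x,r)\le t$ yields some $r'\le r/2$ such that
$$\omega(x,r')\le t\qquad\text{and}\qquad\omega(x,\cdot)\le t+\varepsilon/2\ \text{ on }[r',r].$$
Otherwise, rescaled counterexamples converge to a global minimiser with $0\in K$ and $\omega(0,1)\le t$. By Proposition 5.1, $\omega(0,\cdot)\le t$ on $(0,1]$ and $\omega(0,0^+)\ne t$. Thus $\omega(0,r')<t$ for some $r'\le1/2$. The energies converge uniformly on $[r',1]$, which is a contradiction.

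Iterating the claim gives $\omega(x,\cdot)\le t+\varepsilon/2$ on $(0,r]$. Since $\Theta$ is null, we can choose finitely many admissible levels $t$, with gaps below $\varepsilon/2$, that span the range allowed by (4.1). This proves (a).

(b) A limit of rescaled counterexamples has $\varepsilon\le\omega(0,0^+)\le\theta_*/2$. This contradicts Proposition 5.1.

(c) By (a), $\omega(y,s)\le3\varepsilon$ for $y\in K\cap B_{r/2}(x)$ and $s\le r/2$. Given $B_s(z)\subset B_{r/8}(x)$, let $\varrho:=\max\{s,{\rm dist}(z,K)\}$. Then $\omega(z,\varrho)\le6\varepsilon$. If $s<\varrho$, the disc $B_\varrho(z)$ misses $K$, and (4.3) gives $\omega(z,s)\le C(\varepsilon+\delta)$. ∎

We now count the points of
$$T:=\{x\in K\cap\overline B_2:\ \omega(x,r)>\theta_*/2\text{ for all }r\le1\}.$$

**Lemma 6.2.** *If $\delta$ is small, then $\#T\le C$.*

*Proof.* There is $\eta\in(0,1/2)$ such that, for small $\delta$, all $x,y\in T$ with $0<r:=|x-y|\le\eta$ satisfy
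$$\omega(x,r/\eta)\ge\omega(x,\eta r)+\eta.\tag{6.1}$$
Otherwise, let $\eta,\delta\to0$ and rescale by $r$ at $x$. By Lemma 6.1(a), the limit has $\omega(0,\cdot)$ constant and positive, so it is a crack tip. It also has a point $y\in\mathbb S^1$ with $\omega(y,\cdot)\ge\theta_*/2$. This is impossible, because its gradient is bounded near $y$.

Take $\delta$ so small that Lemma 6.1(a) holds with $\varepsilon=\eta/2$. Let $r_i\le\eta$ be distances from $x\in T$ to other points of $T$, with $r_{i+1}\le\eta^2r_i$. Then (6.1) gives
$$\omega(x,r_{i+1}/\eta)\le\omega(x,r_i/\eta)-\eta/2.$$
By (4.1), the distances from any $x\in T$ to the rest of $T$ therefore meet at most $N_1$ dyadic intervals, with $N_1$ universal.

A bounded set with this property has at most $C^{N_1}$ points. Indeed, if its diameter is $d>0$, split it into $C$ pieces of diameter at most $d/8$. Every point is at distance at least $d/3$ from some other point of the set. Hence each piece has the same property with $N_1-1$, and we conclude by induction. ∎

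We turn to the points outside $T$.

**Lemma 6.3.** *There are $\varepsilon_1,C_1>0$ with the following property. Let $x\in K$, let $u$ be $\varepsilon_1$-small in $B:=B_{C_1r}(x)$, and let $\sigma$ be the supremum of $\omega$ over the discs in $B$.*

- *(a) Every $y\in B_r(x)\setminus K$ is joined in $B\setminus K$ to a point $y'$ such that $B_r(y')\subset B\setminus K$ and $|u(y)-u(y')|\le C\sqrt{\sigma r}$.*
- *(b) The oscillation of $u$ on each component of $B_r(x)\setminus K$ is at most $C\sqrt{\sigma r}$.*

*Proof.* By compactness and Proposition 5.5(a), there is $M$ with the following property. Suppose that $\varrho:={\rm dist}(y,K)>0$ and that $u$ is $1/M$-small in $B_{2M\varrho}(y)$. Then a path of length at most $M\varrho$, at distance at least $\varrho/M$ from $K$, joins $y$ to a point at distance $2\varrho$ from $K$.

By Morrey's lemma, $u$ varies by at most $C\sqrt{\sigma\varrho}$ along this path. Iterating until the distance from $K$ is at least $r$ proves (a), with $\varepsilon_1=1/M$ and $C_1=4M+4$.

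The points $y'$ are covered by boundedly many discs of radius $r/2$ centred at such points. Hence $u(B_r(x)\setminus K)$ is covered by boundedly many balls of radius $C\sqrt{\sigma r}$. A connected subset of their union has diameter at most $C\sqrt{\sigma r}$, which is (b). ∎

**Lemma 6.4.** *There is $\varepsilon>0$ such that, if $u$ is $\varepsilon$-small near $x\in K$, then $x$ is an interior point of an arc in $K$.*

*Proof.* Call $r$ small if $u$ is $\varepsilon$-small in $B_{r/\varepsilon}(x)$. As $\varepsilon\to0$, rescalings by small radii subconverge to global minimisers with $\nabla u=0$ and $0\in K$.

*Step 1: the length ratio stabilises.* Let $k$ be an integer; since $\lambda\le C$, only boundedly many values matter. Suppose that $r$ is small and $\lambda(x,r)\le k+\frac12$. If $\varepsilon$ is small, there is $r'\le r/4$ with
$$\lambda(x,r')\le k+\tfrac12\qquad\text{and}\qquad\lambda(x,\cdot)\le k+\tfrac23\ \text{ on }[r'/2,r/2].$$
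Indeed, by Proposition 5.5(b), a limit of rescaled counterexamples would satisfy $\lambda(0,\cdot)\le k+\frac12$ on $(0,1]$ and $\lambda(0,0^+)\le k$. This is incompatible with the convergence of the length measures.

Take the least $k$ such that $\lambda(x,r)\le k+\frac12$ for arbitrarily small $r$, and iterate. We obtain
$$k-\tfrac12<\lambda(x,s)\le k+\tfrac23\qquad\text{for all sufficiently small }s.\tag{6.2}$$

*Step 2: $u$ is discontinuous at $x$.* Let ${\rm osc}(r)$ be the oscillation of $u$ on $B_r(x)\setminus K$. It is finite by Lemma 6.3. We claim that, for a universal $c_1$, for $\varepsilon$ small, and for all sufficiently small $r$,
$${\rm osc}(r)\ge c_1\sqrt r,\qquad{\rm osc}(r/4)\ge{\rm osc}(r)-\tfrac14c_1\sqrt r.\tag{6.3}$$
The first inequality holds because otherwise some limit would be constant in $B_1$, although $0\in K$.

For the second, consider a convergent sequence $u_j$ of rescaled counterexamples, at radii so small that (6.2) passes to the limit at all scales. By Proposition 5.5(b), the limit has $\lambda(0,\cdot)\equiv k$. Hence every component of $\mathbb R^2\setminus K$ meets $B_{1/4}$.

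Let $y_j\in B_1\setminus K_j$, and let $y_j'$ be given by Lemma 6.3(a). Along a subsequence, $y_j'\to y'\notin K$. Choose $y''\in B_{1/4}$ in the component of $y'$. Then $u_j(y_j)-u_j(y'')\to0$. So the oscillations of $u_j$ on $B_1$ and on $B_{1/4}$ differ by $o(1)$, a contradiction.

Summing (6.3) over the radii $4^{-j}r$ gives ${\rm osc}(0^+)\ge\frac12c_1\sqrt r>0$.

*Step 3: conclusion.* By Lemma 6.3, for sufficiently small $r$ the oscillation of $u$ on each component of $B_r(x)\setminus K$ is less than ${\rm osc}(0^+)$. Moreover, only finitely many of these components meet $B_{r/C_1}(x)$. Hence two of them, $V$ and $W$, have $x$ in their closure.

By (T2), a Jordan curve in $(K\cap B_r(x))\cup\partial B_r(x)$ separates $V$ from $W$. It must pass through $x$. ∎

**Lemma 6.5.** *If $\delta$ is small, then $K\cap\overline B_2$ contains no Jordan curve.*

*Proof.* Rescale counterexamples so that the curves have diameter $1$ and contain $0$. Their lengths are bounded by (4.1). Their constant-speed parametrisations therefore subconverge uniformly to a non-constant closed Lipschitz curve $\gamma$, contained in the jump set $K$ of a global minimiser.

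By lower semicontinuity and Proposition 4.2(b),
$$\int\zeta(\gamma)\|\dot\gamma\|\,dt\le\int_K\zeta\,d\ell\qquad\text{for all non-negative }\zeta\in C_c(\mathbb R^2).$$
By the area formula, $\gamma$ passes exactly once through almost every point of its image. So the derivative of its winding number is not zero, and the complement of $\gamma$ has a bounded component. This contradicts Lemma 5.2. ∎

*Proof of Theorem 3.1.* By (4.1), there is $\varrho\in(1,2)$ with $\#(K\cap\partial B_\varrho)\le C$. Set
$$X:=K\cap\overline B_\varrho,\qquad Z:=X\cap(T\cup\partial B_\varrho).$$
Then $\#Z\le C$ by Lemma 6.2, and $X$ contains no Jordan curve by Lemma 6.5. By Lemmas 6.1(b), 6.1(c), and 6.4, every point of $X\setminus Z$ is interior to an arc in $X$.

Since $X$ has finite length and contains no Jordan curve, the closure of an increasing union of arcs in $X$ is an arc. So every point of $X\setminus Z$ lies on a maximal arc $\Gamma$.

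Suppose that an endpoint $y$ of $\Gamma$ is not in $Z$. Then $y$ is interior to an arc $\Gamma'\subset X$. The set $\Gamma\cap\Gamma'$ is connected, since otherwise $\Gamma\cup\Gamma'$ would contain a Jordan curve. Thus one half of $\Gamma'$ extends $\Gamma$, which contradicts maximality.

Therefore $X$ is the union of $Z$ and of the unique arcs joining pairs of points of $Z$. It is a finite forest whose leaves lie in $Z$, and so it has at most $2\#Z$ edges. ∎

## 7. Regularity of the arcs

Let $u$ be an almost minimiser of $F$, and fix a point of $K$. After an affine change of variables, which preserves our hypotheses, this point is $0$ and $A(0)=I$. Let $F_0$, $\ell$, and $\|\cdot\|$ correspond to $\varphi(0,\cdot)$.

Since $F(u,B_r(x))\le Cr$, we may freeze the coefficients. Thus, for every $\delta>0$, the function $u$ is a $\delta$-minimiser of $F_0$ in a neighbourhood of $0$. By Theorem 3.1, the set $\{k\ne2\}$ is locally finite, and near $0$ the set $K$ is a star with $k(0)\ge1$ branches. We work in such a neighbourhood, and constants may now depend on $u$ and on the base point.

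**Lemma 7.1.** *Let $y\in K$, let $u$ be $\varepsilon_1$-small in $B_{2C_1r}(y)$, and let $\sigma$ be the supremum of $\omega$ over the discs contained in $B_{2C_1r}(y)$. Let $\Gamma\subset K\cap B_r(y)$ be an arc with endpoints $a,b$, and let $\Gamma'\subset\Gamma$ be a subarc with $k=2$ at its interior points. Then*
$$\int_{\Gamma'}\varphi(x,\nu)\,d\mathcal H^1\le\int_{[a,b]}\varphi(x,\nu)\,d\mathcal H^1+C\big(\sigma+h(2r)\big)r.$$

*Proof.* On each component of $B_{2r}(y)\setminus K$, let $\bar u$ be constant and equal to one of the values of $u$ there. By Lemma 6.3(b), $|u-\bar u|\le C\sqrt{\sigma r}$. Each side of $\Gamma'$ borders a single component, so the jump $\xi$ of $\bar u$ across $\Gamma'$ is constant.

Let $W$ be the winding number of $\Gamma$ followed by $[b,a]$. Let $\zeta$ be a cut-off function between $B_{3r/2}(y)$ and $B_{2r}(y)$. For the appropriate sign, the competitor
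$$u+\zeta(\bar u-u)\pm\xi W$$
jumps only on $(K\setminus\Gamma')\cup[a,b]$. Its bulk energy in $B_{2r}(y)$ is at most $C\sigma r$. ∎

**Proposition 7.2.** *Parts (1) and (2) of Theorem 3.2 hold.*

*Proof.* Lemma 6.1(a) applies near $0$ with arbitrarily small $\varepsilon$. Hence $\vartheta=\omega(0,0^+)$ exists, and every blow-up has $\omega(0,\cdot)\equiv\vartheta$.

Suppose first that $\vartheta=0$. By Lemma 6.1(c), $u$ is $\varepsilon$-small near $0$ for every $\varepsilon$, so $k(0)\ge2$ by Lemma 6.4. Let $\Gamma$ be the arc of the star joining two points $a,b$ close to $0$. Apply Lemma 7.1 with $r=2\mathcal H^1(\Gamma)$ and with $\Gamma'$ of at least half the length of $\Gamma$. Absorbing the error term, we get $\mathcal H^1(\Gamma)\le C|a-b|$.

Suppose now that $\vartheta>0$. Proposition 5.1 identifies the blow-ups as in (2), and so $\lambda(0,r)\to1$. Each branch contributes at least $1$ to $\lambda(0,r)$, so $k(0)=1$. The blow-ups have bounded gradient away from $0$. By Lemma 6.1(c), for each $\varepsilon$ there is therefore $c_\varepsilon>0$ such that
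$$u\text{ is }\varepsilon\text{-small in }B_{c_\varepsilon|y|}(y)\text{ for all }y\in K\setminus\{0\}\text{ close to }0.\tag{7.1}$$

Let $\Gamma_y$ be the arc from $0$ to $y$, and let $R:=\max_{\Gamma_y}\|\cdot\|$. Then $2R-\|y\|\le\ell(\Gamma_y)\le(1+o(1))R$, whence $\ell(\Gamma_y)=(1+o(1))\|y\|$. For $a\in\Gamma_b$, the arc $\Gamma$ from $a$ to $b$ thus satisfies $\ell(\Gamma)\le\|a-b\|+o(|b|)$.

For any fixed $c>0$, this gives $\ell(\Gamma)\le2\|a-b\|$ when $\ell(\Gamma)\ge c|b|$ and $b$ is close to $0$. For $c$ small, the remaining case follows from (7.1) and Lemma 7.1. ∎

From now on we assume (H). Set $d(y):=|y|$ if $k(0)=1$, and let $d(y)$ be a small constant otherwise.

We shall use the following replacement. In a disc $B$ of radius $r$, subtract from $\nabla u$ its $L^2$ projection on the closure of $\{\nabla\psi:\psi\in\mathcal T(B)\}$, and call the result $G$. Then $G$ is a gradient in $B\setminus K$ and satisfies (2.1). Orthogonality and almost minimality give
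$$\int_B|\nabla u-G|^2\le C\sup_B|A-I|\int_B|\nabla u|^2+rh(r).\tag{7.2}$$

**Proposition 7.3.** *There is $\mu>0$ with the following property. If $y\in K$ is close to $0$, and $\Gamma\ni y$ is an arc in $K$ of length $r\le c\,d(y)$ with $k=2$ at its interior points, then the unit tangent of $\Gamma$ oscillates by at most $C(r/d(y))^\mu$.*

*Proof.* Let $r\le c\,d(y)$, and let $G$ be the replacement in $B_r(y)$, with stream function $v$. By Theorem 3.2(1), we may normalise $v=0$ q.e. on $K\cap B_{cr}(y)$.

For $s<cr$, the point $y$ lies on an arc of length at least $2s$ with both endpoints on $\partial B_s(y)$. By Theorem 3.2(1) again, these endpoints are at distance at least $cs$. They divide the circle into arcs of length at most $2\pi s/(1+\beta)$, for some $\beta\in(0,1)$. By (2.2) and Wirtinger's inequality,
$$(1+\beta)\int_{B_s(y)}|G|^2\le s\int_{\partial B_s(y)}|G|^2.$$
Integrating and using (7.2), we obtain, for $s\le r$,
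$$\int_{B_s(y)}|\nabla u|^2\le C\Big(\big(\tfrac sr\big)^{1+\beta}+\sup_{B_r(y)}|A-I|\Big)\int_{B_r(y)}|\nabla u|^2+Cr^{1+\alpha}.$$
The same inequality holds in discs that miss $K$, where $G$ is harmonic.

Fix $0<\beta'<\min\{\alpha,\beta\}$. The standard iteration lemma gives $\omega\le C(r/d(y))^{\beta'}$ on all discs contained in $B_r(y)$.

Now let $\gamma$ parametrise $\Gamma$ by arclength, from $a$ to $b$. By Lemma 7.1,
$$\int_0^r\varphi(y,\dot\gamma^\perp)\,dt\le\varphi\big(y,(b-a)^\perp\big)+Cr\,(r/d(y))^{\beta'}.$$
Apply (H) with $\nu=\tau^\perp$, where $\tau:=(b-a)/|b-a|$. This gives
$$\int_0^r|\dot\gamma-\tau|^q\,dt\le Cr\,(r/d(y))^{\beta'}.$$
Campanato's criterion yields the statement with $\mu=\beta'/q$. ∎

This proves Theorem 3.2(3) at points with $k\ge2$. It remains to treat the tips.

**Proposition 7.4.** *If $k(0)=1$, then the arc $K$ is $C^1$ up to $0$.*

*Proof.* Parametrise $K$ by arclength, with $\gamma(0)=0$. By Proposition 7.3, the curves $\gamma(r\,\cdot)/r$ are precompact in $C^1_{\rm loc}(0,\infty)$, and their limits parametrise half-lines. Hence $\dot\gamma-\gamma/|\gamma|\to0$ at $0$.

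In particular, each small circle $\partial B_r$ meets $K$ in exactly one point $re(r)$, and the oscillation of $e$ on $[r/4,r]$ tends to $0$. We must show that $e(r)$ converges.

*Step 1: closeness to a crack tip.* Rescale $B_r$ to $B_1$, keeping the same notation, and set $\varepsilon:=r^{\alpha/2}$. Then $u$ minimises $F_0$ in $B_2$ up to $C\varepsilon^2$. Let $G$ be the replacement in $B_1$, with $v=0$ q.e. on $K$. By (7.2), $\|\nabla u-G\|_2\le C\varepsilon$.

Let $\bar\omega(s):=s^{-1}\int_{B_s}|G|^2$, and let $\mathcal D(s)\ge0$ be the right-hand side of (2.3). Then $|\bar\omega-\omega(0,\cdot)|\le C\varepsilon$ on $[\frac14,1]$, and
$$\Delta:=\bar\omega(1)-\bar\omega(\tfrac14)\ge\int_{1/4}^1\mathcal D(s)\,ds.$$

On $\partial B_s$, write $v=v_s+\tilde v$, where $v_s:=v_{\xi(s),e(s)}$ is the first term of the expansion of $v$ in the functions $\sin(l\theta/2)$, $l\ge1$. The spectral gap gives $\int_{\partial B_s}(|\partial_\tau\tilde v|^2+|\tilde v|^2)\le C\mathcal D(s)$. Moreover,
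$$\partial_n(v-v_s)=\Big(\partial_nv-\frac v{2s}\Big)+\frac{\tilde v}{2s}.$$
Consequently
$$\int_{\partial B_s}|G-G_{\xi(s),e(s)}|^2\le C\mathcal D(s).\tag{7.3}$$
By the first term of (2.3), the functions $s^{-1/2}v(s\,\cdot)$, for $s\in[\frac14,1]$, are at mutual distance at most $C\sqrt\Delta$ in $L^2(\mathbb S^1)$.

Choose $s_0\in(\frac14,1)$ with $\mathcal D(s_0)\le2\Delta$, and put $e_0:=e(s_0)$. As $r\to0$ we have $\Delta\to0$, and $\int_{\partial B_{s_0}}|G|^2=\bar\omega(s_0)+\mathcal D(s_0)\to\vartheta$. Thus $|\xi(s_0)|\ge c$ and $|\xi(s)|\le C$.

The integrals of $v_{\xi,e}$ and $v_{\xi,e}\otimes n$ over $\mathbb S^1$ are fixed non-zero multiples of $\xi$ and $\xi\otimes e$. Therefore $|e(s)-e_0|^2\le C(\Delta+\mathcal D(s))$, and
$$\int_{1/4}^1|e(s)-e_0|^2\,ds\le C\Delta.\tag{7.4}$$

*Step 2: balance of forces.* By (2.4), the quadratic form $Q(G):=|G|^2-\mathsf B(G)\cdot e_0$ is non-negative, and
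$$Q(G_{\xi,e})=\tfrac12|G_{\xi,e}|^2|e-e_0|^2.$$
With $R:=B_1\setminus B_{1/4}$, estimates (7.3) and (7.4) then give $\int_RQ(G)\le C\Delta$.

Apply (2.5) with $z=-e_0$, $t=\varepsilon$, and $\zeta$ decreasing linearly from $1$ to $0$ on $[\frac14,1]$. Since $|x|$ is monotone along $K$, the length $\ell$ increases by at most $t\|e_0\|$. Almost minimality gives
$$\tfrac43\int_R\mathsf B(\nabla u)\cdot e_0\le\|e_0\|+C\varepsilon.$$
By monotonicity, $\frac43\int_R|G|^2\ge\bar\omega(1)$. We conclude that
$$\omega(0,1)\le\|e_0\|+C(\Delta+\varepsilon).\tag{7.5}$$

*Step 3: convergence.* Return to the original variables. Let $r_j:=2^{-j}$, let $\Delta_j$ be the corresponding value of $\Delta$, and let $\bar e_j$ be the mean of $e$ on $[r_{j+1},r_j]$. For $M$ large, the numbers
$$H_j:=\omega(0,r_j)-\vartheta+Mr_j^{\alpha/2}$$
satisfy $H_j-H_{j+2}\ge\Delta_j+r_j^{\alpha/2}$. They tend to $0$, so they are positive. From (7.4) and (7.5) we get
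$$|\bar e_j-\bar e_{j+1}|^2\le CH_j,\qquad H_j\le\max_{[r_{j+2},r_j]}\|e(\cdot)\|-\vartheta+C(H_j-H_{j+2}).\tag{7.6}$$

Suppose that $e(r)$ does not converge. Its set of limit points is connected, so it contains $\mathbb S^1\cap B_{3\eta}(e_*)$ for some $e_*\in\mathbb S^1$ and $\eta>0$. By Theorem 3.2(2), $\|\cdot\|=\vartheta$ on this set.

Choose $j_0$ large with $|\bar e_{j_0}-e_*|<\eta$. As long as $j\ge j_0$ and $|\bar e_j-e_*|<2\eta$, the second inequality in (7.6) gives $H_{j+2}\le(1-1/C)H_j$. By the first, the sum of $|\bar e_j-\bar e_{j+1}|$ over these indices is at most $C(H_{j_0}+H_{j_0+1})^{1/2}<\eta$.

So $\bar e_j$ never leaves $B_{2\eta}(e_*)$, and it converges. Then $e(r)$ converges as well, a contradiction. ∎

We end with the junctions, where the argument is that of [24].

**Proposition 7.5.** *Part (4) of Theorem 3.2 holds.*

*Proof.* Let $k:=k(0)\ge3$. The outgoing tangents $\tau_1,\dots,\tau_k$ are distinct by Theorem 3.2(1). Any blow-up is a global minimiser with zero gradient that jumps on the corresponding rays. Let $p_i$ be the gradient of $\|\cdot\|$ at $\tau_i$. Moving the vertex gives $\sum_ip_i=0$, which is the stated balance condition.

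For $i\ne j$ we may replace $[0,\tau_i]\cup[0,\tau_j]$ by $[0,z]\cup[z,\tau_i]\cup[z,\tau_j]$, by adding suitable multiples of the characteristic functions of two triangles. Letting $z\to0$ gives $(p_i+p_j)\cdot z\le\|z\|$ for all $z$.

Taking $z=\tau_i$ yields $p_j\cdot\tau_i\le0$. The inequality is strict, since otherwise $p_i+p_j$ would be a second subgradient at $\tau_i$.

The matrix $(p_j\cdot\tau_i)$ thus has zero row sums and negative off-diagonal entries. Looking at a largest coordinate shows that its kernel consists of the constant vectors. Its rank is therefore $k-1$, and it is also at most $2$. Hence $k=3$. ∎

## References

1. L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.
2. L. Ambrosio, N. Fusco, D. Pallara, Partial regularity of free discontinuity sets II, *Ann. Scuola Norm. Sup. Pisa* 24 (1997).
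3. J. Andersson, H. Mikayelyan, Regularity up to the crack-tip for the Mumford–Shah problem, arXiv:1512.05094.
4. A. Bonnet, On the regularity of edges in image segmentation, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 13 (1996).
5. A. Bonnet, G. David, Cracktip is a global Mumford–Shah minimizer, *Astérisque* 274 (2001).
6. A. Braides, A. Defranceschi, E. Vitali, Homogenization of free discontinuity problems, *Arch. Ration. Mech. Anal.* 135 (1996).
7. G. C. Brusca, D. Donati, S. Scalabrino, C. Trifone, E. Voglino, $\Gamma$-convergence of convolution-type functionals for free discontinuity problems, arXiv:2603.24192.
8. A. Chambolle, Image segmentation by variational methods: Mumford and Shah functional and the discrete approximations, *SIAM J. Appl. Math.* 55 (1995).
9. A. Chambolle, M. Goldman, M. Novaga, Plane-like minimizers and differentiability of the stable norm, *J. Geom. Anal.* 24 (2014).
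10. J. Cheeger, A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, *Comm. Pure Appl. Math.* 66 (2013).
11. G. Dal Maso, G. A. Francfort, R. Toader, Quasistatic crack growth in nonlinear elasticity, *Arch. Ration. Mech. Anal.* 176 (2005).
12. G. Dal Maso, R. Toader, A model for the quasi-static growth of brittle fractures: existence and approximation results, *Arch. Ration. Mech. Anal.* 162 (2002).
13. G. David, $C^1$-arcs for minimizers of the Mumford–Shah functional, *SIAM J. Appl. Math.* 56 (1996).
14. G. David, *Singular Sets of Minimizers for the Mumford–Shah Functional*, Birkhäuser, 2005.
15. G. David, J.-C. Léger, Monotonicity and separation for the Mumford–Shah problem, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 19 (2002).
16. F. Deangelis, Solution of the Mumford–Shah conjecture, arXiv:2609.26732.
17. E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, *Arch. Ration. Mech. Anal.* 108 (1989).
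18. C. De Lellis, M. Focardi, *The Regularity Theory for the Mumford–Shah Functional on the Plane*, arXiv:2308.14660.
19. C. De Lellis, M. Focardi, S. Ghinassi, Endpoint regularity for 2d Mumford–Shah minimizers: on a theorem of Andersson and Mikayelyan, *J. Math. Pures Appl.* 155 (2021).
20. J. Fischer, A monotonicity formula for minimizers of the Mumford–Shah functional in 2d and a sharp lower bound on the energy density, arXiv:2203.13177.
21. M. Gobbino, Finite difference approximation of the Mumford–Shah functional, *Comm. Pure Appl. Math.* 51 (1998).
22. K. Kuratowski, *Topology*, Vol. II, Academic Press, 1968.
23. C. Labourie, A. Lemenant, M. Nahon, Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula, arXiv:2611.09562.
24. G. Lawlor, F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, *Pacific J. Math.* 166 (1994).
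25. D. Mumford, J. Shah, Optimal approximations by piecewise smooth functions and associated variational problems, *Comm. Pure Appl. Math.* 42 (1989).
26. OpenAI, Interior regularity of planar Mumford–Shah minimizers, preprint, github.com/openai/math, 2026.
27. L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, *Ann. of Math.* 118 (1983).
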